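# Non-radial dynamics of the 3D Zakharov system beyond the ground state energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the solutions of the 3D Zakharov system that stay bounded in the energy space, with no symmetry and no restriction on the energy. At large times such a solution splits into a dispersed part and finitely many non-radiating solutions. Their number is at most the square root of the mass-energy, measured in units of the ground state. Along a suitable sequence of times all of them are precompact. If there are none, the solution scatters, under a low-frequency condition on the wave datum. Slightly above the ground state this yields a non-radial trichotomy: dispersion, growup, or recurrence to the ground states. The main new ingredients are a convexity argument for the collinear three-wave resonance and an anisotropic Gagliardo–Nirenberg inequality.

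## 1. Introduction

The Zakharov system [Z] for Langmuir waves on $\mathbb R^{1+3}$ is
$$i\partial_tu+\Delta u=nu,\qquad \alpha^{-2}\partial_t^2n-\Delta n=\Delta|u|^2 .$$
A rescaling makes the ion sound speed $\alpha$ equal to $1$. With $D=\sqrt{-\Delta}$ and $N=n+iD^{-1}\partial_tn$, it becomes
$$(i\partial_t+\Delta)u=(\operatorname{Re}N)u,\qquad (i\partial_t-D)N=D|u|^2. \tag{1.1}$$
We take $\mathbf u=(u,N)\in\mathcal H=H^1\times L^2$ and write $U(t)=(e^{it\Delta},e^{-itD})$. The conserved mass and energy are
$$M=\|u\|_2^2,\qquad E=\|\nabla u\|_2^2+\int n|u|^2+\tfrac12\|N\|_2^2 .$$
Let $Q$ be the ground state of $-\Delta Q+Q=Q^3$, and put $M_0=\|Q\|_2^2$ and $Q_a=aQ(a\,\cdot)$. Let $\mathcal Q_a$ be the set of translates of $(e^{i\theta}Q_a,-Q_a^2)$, and $d_a$ the distance to it in $\mathcal H$. On $\mathcal Q_a$ we have $EM=M_0^2$, and the action $S_a=E+a^2M$ equals $2aM_0$.

The system is locally well-posed in $\mathcal H$ [BC, GTV], and weak solutions are unique [MN]. For radial data, small solutions scatter [GN1], and those with $EM<M_0^2$ scatter or grow up [GNW]. Guo and Nakanishi [GN2] classified the radial dynamics slightly above this level. Radial finite-time blow-up was obtained in [Yi, Liu]. Without symmetry, scattering was proved for small data with angular regularity [GLNW] or weights [HPS], and [GN2, CN] list even the small-data problem in $\mathcal H$ as open. In four dimensions, Candy and Nakanishi [CN] proved non-radial scattering below the ground state.

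Our subject is the non-radial dynamics at all energies. We use the following terms.

- A bounded sequence in $\mathcal H$ *vanishes* if every sequence of its translates tends weakly to $0$. Its first components then tend to $0$ in $L^p$ for $2<p<6$.
- A solution *disperses* if it is bounded on $[0,\infty)$ and vanishes along every $t_n\to\infty$. It *scatters* if $U(-t)\mathbf u(t)$ converges in $\mathcal H$.
- A bounded solution on $\mathbb R$ is *non-radiating* if $U(-t)\mathbf u(t)\rightharpoonup0$ as $t\to\pm\infty$. It is *precompact* if its orbit is precompact modulo translations.

**Theorem 1.1.** *Let $\mathbf u$ be a solution bounded in $\mathcal H$ on $[0,\infty)$. Every sequence $t_n\to\infty$ has a subsequence such that, for each $t\in\mathbb R$,*
$$\mathbf u(t_n+t)=\sum_{j=1}^m\mathbf w^j(t,\cdot-x_n^j)+\mathbf r_n(t),\qquad m^2\le E(\mathbf u)M(\mathbf u)/M_0^2. \tag{1.2}$$
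*Here the $\mathbf w^j$ are nonzero non-radiating solutions, $|x^j_n-x_n^{j'}|\to\infty$ for $j\ne j'$, and $\mathbf r_n(t)$ vanishes. Exactly one of the following holds.*

1. *$m=0$ for every sequence, so $\mathbf u$ disperses. If also $N(0)\in\dot H^{-1/2}$, then $\mathbf u$ scatters.*
2. *$m\ge1$ for every sequence, and for some sequence all the $\mathbf w^j$ are precompact.*

Near the ground state energy the profile can be located.

**Theorem 1.2.** *For each $a>0$ there are $\varepsilon_0,C>0$ such that every solution with $S_a\le 2aM_0+\varepsilon^2$, $0\le\varepsilon\le\varepsilon_0$, satisfies one of the following forward in time.*

1. *It disperses, and it scatters if $N(0)\in\dot H^{-1/2}$.*
2. *It grows up, that is, it is unbounded in $\mathcal H$ on its maximal interval.*
3. *It is global and bounded, and $\liminf_{t\to\infty}d_a(\mathbf u(t))\le C\varepsilon$.*

*Given $\delta>0$, if $\varepsilon$ is small enough, every solution in case 3 with $\limsup\|\mathbf u(t)\|_{\mathcal H}\le1/\delta$ is trapped: $\limsup d_a(\mathbf u(t))\le\delta$.*

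**Theorem 1.3.** *A solution with $EM\le M_0^2$ either behaves as in case 1, or grows up, or satisfies $d_a(\mathbf u(t))\to0$ with $a=M_0/M$.*

*Remark.* Theorem 1.1 is a weak form of soliton resolution, in the spirit of Tao [T1, T2] and Duyckaerts, Kenig and Merle [DKM]. We do not show that $\mathbf r_n$ is a free wave when $m\ge1$, or that precompact solutions are solitons. We do not remove the condition $N(0)\in\dot H^{-1/2}$ from the scattering statement. Theorem 1.2 is less precise than its radial model in [GN2]: it does not exclude infinitely many returns to $\mathcal Q_a$ after excursions of very large norm, and it gives no invariant manifolds.

Sections 2 and 3 treat precompact solutions. Sections 4–6 prove a scattering criterion valid at any energy, and Section 7 proves the theorems. There are three main difficulties.

- *Moving centers.* As in [CN], we treat subsonic and supersonic motion separately. In three dimensions the sign of the moving virial depends on the angular distribution of $\widehat{|u|^2}$, which Lemma 3.1 controls.
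- *Collinear resonance.* Waves with frequencies $\frac{1+r}2\omega$, $\frac{1-r}2\omega$ and $r\omega$, where $|\omega|=1$, interact at full strength on boxes of size $R\times\sqrt R\times\sqrt R$, for every large $R$. So smallness in $L^4$ does not make the problem perturbative. We show that a long chain of such interactions has a strictly convex front, which is impossible at bounded speed. This has a distant ancestor in the log-convexity of [EKPV].
- *Low frequencies.* Our estimates lose at low wave frequencies. We show that the loss is harmless on average over the interactions.

The use of bilinear restriction estimates for (1.1) goes back to [CHN].

### 1.1. Notation

We write $\rho=|u|^2$ and $(\cdot|\cdot)$ for the $L^2$ product. The Fourier transform is unitary, and $P_\lambda$, $\lambda\in2^{\mathbb Z}$, are smooth Littlewood–Paley projections. Implicit constants may depend on a bound $B$ for the solution in $\mathcal H$.

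## 2. Localized virial identity

### 2.1. Virial identity

Put $\phi=D^{-1}\operatorname{Im}N$, so that $\partial_tn=-\Delta\phi$ and $\partial_t\phi=-n-\rho$. Let $p_S=\operatorname{Im}(\bar u\nabla u)$, $p_W=n\nabla\phi$ and $p=p_S+p_W$, with integrals $P_S,P_W,P$. Then $\partial_t\rho+2\nabla\cdot p_S=0$ and $\partial_tp_j+\partial_kT_{jk}=0$, where
$$T_{jk}=2\operatorname{Re}\partial_ju\,\partial_k\bar u+\partial_j\phi\,\partial_k\phi+\delta_{jk}\big(n\rho+\tfrac12n^2-\tfrac12|\nabla\phi|^2-\tfrac12\Delta\rho\big).$$
Let $\psi_R(x)$ be $x$ times a smooth cutoff to $|x|\le R$. Set
$$V_R=\iint\rho(x')\,\psi_R(x-x')\cdot p(x)+M\int nP_{>1/R}\phi,\qquad \mathcal K=2\|\nabla u\|_2^2+2\int n\rho+\tfrac12\|N\|_2^2 .$$
The conservation laws give
$$\partial_tV_R=M\mathcal K-2P_S\cdot P+\mathcal E_R. \tag{2.1}$$
Both $V_R$ and $\mathcal E_R$ are translation-invariant continuous polynomials on $\mathcal H$. Each term of $\mathcal E_R$ contains a bounded multiplier that tends to zero pointwise. Hence $\mathcal E_R$ and its Fréchet derivative tend to $0$ uniformly on compact sets as $R\to\infty$. Moreover $V_R=\mathcal K=P=0$ on $\mathcal Q_a$, so $\mathcal E_R=0$ there.

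### 2.2. Speed of precompact solutions

Let $\mathbf u$ be precompact with $u\neq0$. Its center $x_*(t)$ can be chosen Lipschitz. Let $y=y(I)$ be the mean of $\dot x_*$ over an interval $I$, and denote time means by a bar. Differentiating $\int\psi_R(x-x_*)\rho$ and using (2.1), we get as $|I|\to\infty$
$$2\overline{P_S}=My+o(1),\qquad \overline{\mathcal K}-y\cdot\overline{P_W}-\tfrac12M|y|^2=o(1). \tag{2.2}$$
The next lemma uses the positivity of the source, following the idea of [CN].

**Lemma 2.1.** *Every half-line contains intervals $I_n$ with $|I_n|\to\infty$ and $\limsup|y(I_n)|\le1$.*

*Proof.* Otherwise $|x_*(t)-x_*(s)|\ge(1+c)|t-s|$ for large $|t-s|$ on a half-line, say $[0,\infty)$. With $F(s)=se^{-s^2}$, consider the free wave
$$\Psi(t,x)=\big(F(|x|-t)+F(|x|+t)\big)/|x| .$$
It is nonnegative for $|x|\ge|t|$, equals $2$ at the origin, and obeys $|\Psi|\lesssim\langle t\rangle^{-1}\langle|x|-|t|\rangle^{-2}$. Put $\Psi_s=\Psi((t-s)/L,(x-x_*(s))/L)$.

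We have $\int_0^\infty|\Psi_s(t,x)|\,ds\le CL$ for $t\ge0$. Indeed, the factor $\langle|x|-|t|\rangle^{-2}$ is integrable except on the range $|t-s|\sim|x-x_*(t)|$, where $\langle t\rangle^{-1}$ suffices. Choose $R_0$ so that the mass outside $|x-x_*(t)|\le R_0$ is tiny, and then $L$ large. Inside this ball $\Psi_s\ge0$ for all $s\geq 0$, and $\Psi_s\ge1$ for $|t-s|\le c'L$. Therefore
$$\int_S^{2S}\!\int_0^{3S}\!\!\int\rho\,\Psi_s\,dx\,dt\,ds\gtrsim SL .$$
On the other hand $\Psi_s=\operatorname{Re}De^{-i(t-s)D}g_s$, where the $g_s$ are translates of one $L^2$ function. By (1.1), the integral in $(t,x)$ is bounded by the values of $|(N(t)|e^{-i(t-s)D}g_s)|$ at $t=0$ and $t=3S$. These are $o(1)$ as $S\to\infty$ by precompactness, a contradiction. ∎

## 3. Variational analysis

### 3.1. An anisotropic inequality

The sharp Gagliardo–Nirenberg inequality reads
$$\|f\|_4^4\le\mathcal G(f):=\frac4{M_0}\|f\|_2\big(\|\nabla f\|_2^2/3\big)^{3/2}.$$
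Testing it on $e^{-|x|}$ gives $M_0\le32\pi/3^{3/2}$.

**Lemma 3.1.** *For $0\le f\in H^1$, $\rho=f^2$ and $0<\beta\le1$,*
$$\int\frac{|k|^2|\hat\rho(k)|^2}{\beta k_1^2+k_2^2+k_3^2}\,dk\le\frac{199+\sqrt\beta}{200\sqrt\beta}\,\mathcal G(f).$$

*Proof.* Let $\ell=2\|\partial_1f\|_2^2/(\|\partial_2f\|_2^2+\|\partial_3f\|_2^2)$. Rescale the amplitude, $x_1$ and $(x_2,x_3)$ so that $\|f\|_2=1$ and $\mathcal A=\int\nabla f\otimes\nabla f$ has $\mathcal A_{11}=1$ and trace $3$. Let $\nu$ be the radial projection of $\frac{M_0}4|\hat\rho|^2dk$ to the sphere. Its mass $r$ is at most $1$. With $\mu=|\omega_1|$ and $\sigma^2=\beta\ell$, the left side of the lemma times $\sqrt\beta/\mathcal G(f)$ equals
$$\Big(\frac3{\ell+2}\Big)^{3/2}\big(\sigma r+(\ell-\sigma^2)H\big),\qquad H=\int\frac{\sigma\mu^2\,d\nu}{1-(1-\sigma^2)\mu^2}. \tag{3.1}$$
The density of $\nu$ with respect to normalized area is $\frac{M_0}{8\pi}\|(g_\omega^2)'\|_2^2$, where $g_\omega(s)^2=\int_{x\cdot\omega=s}\rho$.

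*Upper bound for the density.* For $g\ge0$ on $\mathbb R$ with $\|g\|_2=1$ and maximum $h$,
$$\tfrac23h^3\le\int g\sqrt{h^2-g^2}\,|g'|\le\big(h^2\|g'\|_2^2-\|gg'\|_2^2\big)^{1/2}.$$
Maximizing in $h$ gives $\|(g^2)'\|_2^2\le\frac4{\sqrt3}\|g'\|_2^3$. Also $\|g_\omega'\|_2\le\|e\cdot\nabla f\|_2$ whenever $e\cdot\omega=1$. So the density is at most $\frac{16}9(\omega\cdot\mathcal A^{-1}\omega)^{-3/2}$.

The section of the ellipsoid $\{k\cdot\mathcal A^{-1}k\le1\}$ at height $k_1$ has area $\pi\sqrt{\det\mathcal A}(1-k_1^2)\le\pi(1-k_1^2)$. Hence the ellipsoid has no more volume in a circular cone about the $k_1$ axis than the unit ball does. This gives $\nu(\mu>t)\le\frac{16}9(1-t)$.

*Lower bound for the density.* Let $F$ be the integral of $\rho$ along a unit vector $e$. The mean of the density over the great circle $e^\perp$ is $\frac{M_0}{4\pi}\|F\|_{\dot H^{1/2}}^2$. The sharp Sobolev inequality [Lie] gives $\|F\|_{\dot H^{1/2}}^2\ge\sqrt\pi\|F\|_4^2$. Applying $\|g\|_4^4\le3^{-1/2}\|g\|_2^3\|g'\|_2$ on each line,
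$$4r/M_0=\|f\|_4^4\le3^{-1/2}\|F\|_3^{3/2}(e\cdot\mathcal Ae)^{1/2}\le3^{-1/2}\|F\|_4^{4/3}(e\cdot\mathcal Ae)^{1/2}.$$
So that mean is at least $2\cdot3^{3/4}(\pi M_0)^{-1/2}r^{3/2}(e\cdot\mathcal Ae)^{-3/4}$, and the constant exceeds $5/9$.

Under rotations about the $k_1$ axis, $e\cdot\mathcal Ae$ has mean $1$, so Jensen's inequality removes the last factor. Area measure on $\{\mu<t\}$ is a positive mixture of such rotated circles, because
$$\int_\mu^t s\,(t^2-s^2)^{-1/2}(s^2-\mu^2)^{-1/2}ds=\pi/2 .$$
Thus $\nu(\mu>t)\le r-\frac59r^{3/2}t\le1-\frac59t$.

*Conclusion.* The two bounds cross at $t=7/11$. They give
$$m_j:=\int\mu^{2j}d\nu\le\frac{16-11(7/11)^{2j+1}}{9(2j+1)}\le\frac{0.995}{j+1}\qquad(j\ge1).$$
Indeed, $j+1$ times the middle term is below $0.976$, $0.991$, $0.987$ for $j=1,2,3$, and below $80/81$ afterwards.

We claim $H\le0.995c$, where $c=\max(\frac12,\frac{4-\sigma}6)$. For $\sigma\ge1$, concavity in $\mu^2$ gives $H\le\frac12\sqrt{m_1/(1-m_1)}<0.49$. For $\sigma<1$, a geometric series gives
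$$H\le0.995\,\sigma\,\frac{-2\log\sigma-(1-\sigma^2)}{(1-\sigma^2)^2}\le0.995\,\frac{4-\sigma}6 .$$
The last step holds because $2\log\sigma+1-\sigma^2+(4-\sigma)(1-\sigma^2)^2/(6\sigma)$ vanishes at $1$ and has derivative $-2(1-\sigma^2)(1-\sigma)^3/(3\sigma^2)$.

By convexity $((\ell+2)/3)^{3/2}\ge c\ell+2c-4c^3$. Also $\sigma-c\sigma^2\le2c-4c^3$: this is clear for $c=\frac12$, and otherwise the difference is $4(2c-1)^3$. So (3.1) is at most $1$ when $(r,H)$ is replaced by $(1,c)$. The first summand is then at most $\sqrt\beta$, and the factor $0.995$ in the second gives the lemma. ∎

**Lemma 3.2.** *Let $u\ne0$, $|y|\le1$ and $\|\nabla|u|\|_2^2\le A\le\|\nabla u\|_2^2$. Suppose $s:=(AM/3M_0^2)^{1/2}\ne1$. Then $\mathcal F=2A+2\int n\rho+\frac12\|N\|_2^2-y\cdot P_W$ satisfies*
$$\operatorname{sgn}(1-s)\,\mathcal F\ge\frac{2s^2}{|1-s^2|}\Big[\frac{M_0^2}M\Big(1+\frac{(1-s)^2}{100(1+s^2)}\Big)-E\Big].$$

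*Proof.* By scaling take $M=M_0$, and let $y$ point along the $x_1$ axis. Put $\vartheta=(1+s^2)/(1-s^2)$ and $E_A=A+\int n\rho+\frac12\|N\|_2^2\le E$. Minimizing over $\hat n(k)$ and $\hat\phi(k)$ gives
$$\operatorname{sgn}(\vartheta)\mathcal F+|\vartheta-1|E_A\ge|1+\vartheta|A-\frac{(1+\vartheta)^2}{2|\vartheta|}\int\frac{|\hat\rho|^2\,dk}{1-k_1^2/(\vartheta|k|)^2}.$$
Apply Lemma 3.1 with $\sqrt\beta=\sqrt{1-\vartheta^{-2}}=2s/(1+s^2)$. The right side is at least $|\vartheta-1|M_0\big(1+(1-\sqrt\beta)/100\big)$. ∎

### 3.2. Rigidity

We use the standard stability of $Q$ (see [DR, Section 2]). If $M$ and $\|\nabla u\|_2$ are close to their values on $\mathcal Q_a$, and $S_a\le2aM_0+\varepsilon^2$ with $\varepsilon$ small, then
$$d_a(\mathbf u)\lesssim\varepsilon+\big|\|\nabla u\|_2^2-\|\nabla Q_a\|_2^2\big|. \tag{3.2}$$
This reduces to the Schrödinger case because $E=\|\nabla u\|_2^2-\frac12\|u\|_4^4+\frac12\|N+\rho\|_2^2$.

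**Proposition 3.3.** *A precompact solution with $u\ne0$ has $EM\ge M_0^2$. If $S_a\le2aM_0+\varepsilon^2$ with $\varepsilon$ small, then $\inf d_a(\mathbf u(t))\lesssim\varepsilon$ on every half-line. If $\varepsilon=0$, then $\mathbf u(t)\in\mathcal Q_a$.*

*Proof.* Let $s(t)$ correspond to $A=\|\nabla u(t)\|_2^2$. Suppose $EM\le M_0^2+O(\varepsilon^2)$, and that $\inf|s(t)-1|>C\varepsilon$ on a half-line, with $C$ large. Take the intervals of Lemma 2.1.

If $s>1$, Lemma 3.2 bounds the second expression in (2.2) above by a negative constant. If $s<1$, note that
$$2\overline{\|\nabla u\|_2^2}-\tfrac12M|y|^2=2\overline{\|(\nabla-iy/2)u\|_2^2}+o(1)\ge2\overline{\|\nabla|u|\|_2^2}+o(1).$$
Lemma 3.2 with $A=\|\nabla|u|\|_2^2$, which is bounded below by precompactness, then gives a positive lower bound. Both cases contradict (2.2).

Since $EM\ge M_0^2(3s^2-2s^3)$, the inequality $EM<M_0^2$ would keep $s$ away from $1$. This proves the first claim. The bound on $S_a$ now gives $EM=M_0^2+O(\varepsilon^2)$ and $M=M_0/a+O(\varepsilon)$, so (3.2) gives the second.

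Let $\varepsilon=0$. Then $P=0$, since $P$ is conserved and $\inf d_a=0$. If $\mathbf u\notin\mathcal Q_a$, then $s(t)\ne1$ for all $t$. By Lemma 3.2 and (3.2), $\mathcal K$ has a fixed sign and $|\mathcal K|\gtrsim|1-s|\gtrsim d_a$. By the mean value theorem, $|\mathcal E_R|\le o(1)d_a$ on the orbit. So $V_R$ is strictly monotone for large $R$. But $V_R\to0$ along sequences $t\to\pm\infty$, a contradiction. ∎

## 4. Trilinear estimates

### 4.1. Function spaces

We use the spaces $U^p,V^p$ adapted to the free flows [HHK], localized in time by extension by zero. For $p<q$ we have $U^p\subset V^p\subset U^q$, and bounded sets of $V^p$ are uniformly approximated in $V^q$ by functions made of boundedly many free pieces. The part of $u$ with modulation at least $L$ is $O(L^{-1/q}\|u\|_{V^q})$ in $L^q_tL^2_x$. Duhamel integrals are estimated in $U^{q'}$ by testing against $V^q$.

Fix $q>2$ close to $2$. Summing over unit frequency cubes $C$, put
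$$\|u\|_{X^s}^2=\sum_C\langle C\rangle^{2s}\|P_Cu\|_{V^q}^2,\qquad\|u\|_{Y^s}^2=\sum_C\langle C\rangle^{2s}\|P_Cu\|_{U^{q'}}^2,$$
and let $\mathcal X=X^{5/6}\times V^q$ and $\mathcal Y=Y^{5/6}\times U^{q'}$. We quote two restriction theorems.

**Theorem A** (Yang [Ya, Theorem 1.1]). *If $\hat f,\hat g$ are supported in two fixed disjoint compact subsets of $\mathbb R^3$, $p>1$ and $1/p+2/r=2$, then $\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^p_tL^r_x}\lesssim\|f\|_2\|g\|_2$.*

By Khintchine's inequality this extends to $U^2\times U^2$.

**Theorem B** (Bejenaru [Be]). *Suppose the unit normals $\nu_j$ of three small pieces of hypersurfaces in $\mathbb R^4$ always satisfy $|\nu_1\wedge\nu_2\wedge\nu_3|\ge c$. Suppose their shape operators satisfy $|\nu_1\wedge\nu_2\wedge\nu_3\wedge\mathsf S_je|\ge c|e|$ for $e\perp\nu_1,\nu_2,\nu_3$. Then the product of the extension operators maps $(L^2)^3$ to $L^p$ for $p>14/15$. The bound is determined by $p$, $c$ and finitely many derivatives of the parametrizations.*

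### 4.2. The basic estimate

For disjoint intervals $I,I'$ at distance $d$, define
$$\Lambda_I(N,v,u)=\int_I\!\int Nv\bar u,\qquad\Omega_I(u,v)=\int_Ie^{itD}P_\lambda(u\bar v)\,dt,\qquad\Theta(I,I')=\Big(\frac{|I|}{|I|+d}\cdot\frac{|I'|}{|I'|+d}\Big)^{0.49}.$$

**Lemma 4.1.** *Let $\gamma_\lambda=\max(\lambda^{-2/5},\lambda^{-1/5})$. For $u,v,u',v'$ in the unit ball of $X^0$,*
$$|\Lambda_I(P_\lambda N,v,u)|\lesssim\gamma_\lambda\|N\|_{V^q},\qquad|(\Omega_I(u,v)|\Omega_{I'}(u',v'))|\lesssim\langle\lambda\rangle\gamma_\lambda^2\,\Theta(I,I'). \tag{4.1}$$

*Proof.* Split the Schrödinger frequencies into cubes of side $c\lambda$, with $c$ small. Each cube interacts with $O(1)$ others, and the summation costs at most $1+\lambda^{-C(q-2)}$. Fix two cubes and rescale parabolically, which gives a factor $\lambda^{-1/2}$ for each $\Lambda$ or $\Omega$. Now $u,v$ have frequencies $\xi_0+O(c)$ and $\eta_0+O(c)$, with $k_0=\xi_0-\eta_0$ of size $1$. The wave group is $e^{-itD/\lambda}$.

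Put $\sigma=\lambda^{1/2}+\lambda$. It suffices to prove three bounds:

- (a) $|\Lambda|\lesssim\sigma^{1/4}$ for unit vectors of $U^2$;
- (b) $|\Lambda|\lesssim(\lambda+\lambda^{-1})^C$ for unit vectors of $U^{q_0}$, for some $q_0>2$;
- (c) $|(\Omega_I|\Omega_{I'})|\lesssim\lambda\sqrt{|I||I'|}/d$ for unit vectors of $U^2$, if $|I|,|I'|\le d$.

Indeed, we interpolate (a) and (c) with (b) on atoms. If only one interval is shorter than $d$, we split the other dyadically by distance. If neither is, the second estimate follows from the first.

*Flux bound.* Let $G$ be the wave kernel, smoothly restricted to $k_0+O(c)$. For $t\sim R$, split it into sectors of angle $\varrho^{-1/2}$, where $\varrho=\langle R/\lambda\rangle$, as in [SSS]. The piece in direction $\nu$ is bounded by
$$\varrho^{-1}\langle\nu\cdot x-t/\lambda\rangle^{-10}\langle\varrho^{-1/2}|x\wedge\nu|\rangle^{-10}.$$
Let $G^\Gamma$ be the sum of these majorants over the sectors meeting $\Gamma\subset S^2$, and let $\varphi=\sup_{\nu\in\Gamma}\nu\cdot x-t/\lambda$. For $\nu\in\Gamma$ we have $\nu\cdot x-t/\lambda\le\varphi\le|x|-t/\lambda$. It follows that $G^\Gamma\lesssim(\lambda/R)\langle\varphi\rangle^{-2}$.

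Put $V=\xi_0+\eta_0$. Let $\Gamma_\pm$ be the set of directions within $O(c)$ of that of $k_0$ on which $\pm(V\cdot\nu-1/\lambda)\ge-Cc$. If $\Gamma\subset\Gamma_+$, then $(\partial_t+2\xi_0\cdot\nabla)\varphi\gtrsim1$ and $|\nabla\varphi|\le1$. For free $u$, differentiate $\int\arctan(c\varphi)|u|^2$. The error is absorbed, because $(\nabla-i\xi_0)u$ is $O(c)$ times $u$ in the $L^2$ norm with weight $\langle c\varphi\rangle^{-2}$. Hence
$$\iint G^\Gamma|u|^2\lesssim(\lambda/R)\|u\|_{U^2}^2. \tag{4.2}$$
The same holds for $v$ if $\Gamma\subset\Gamma_-$. It also holds for all translates and space-time reflections of $G^\Gamma$.

*Proof of (c).* Sort the sectors according to which of $u,v$ and which of $u',v'$ obeys (4.2). If these are $u$ and $u'$, apply Cauchy–Schwarz to the products $|u(t,x)v'(t',x')|$ and $|v(t,x)u'(t',x')|$. The two resulting integrals are $O(\lambda|I'|/d)$ and $O(\lambda|I|/d)$. The other cases are identical.

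*Proof of (a).* If $u$ or $v$ has modulation at least $c$, put it in $L^2_{t,x}$ and the other factors in $L^4_{t,x}$, where $\|N\|_{L^4}\lesssim\lambda^{1/4}$. So assume both have modulation $O(c)$.

On the frequencies with $||k|/\lambda-V\cdot k|\sim L\gg c$, which have measure $O(\lambda L)$, only the part of $N$ with modulation $\gtrsim L$ contributes. It is $O(L^{-1/2}(\lambda L)^{1/4})$ in $L^2_tL^4_x$, and $u\bar v\in L^2_tL_x^{4/3}$ by Theorem A. This sums in $L$.

There remains $\Pi N$, where $\Pi$ is a smooth cutoff to $||k|/\lambda-V\cdot k|\lesssim c$. With $w=|uv|^{1/2}$,
$$|\Lambda(\Pi N,v,u)|\le\|w^{1/2}\Pi N\|_{L^2}\|uv\|_{L^{3/2}}^{3/4}. \tag{4.3}$$
By Theorem A and $TT^*$, it suffices to show $\|w^{1/2}Tw^{1/2}\|\lesssim\sigma^{1/2}$ on $L^2_{t,x}$, where $T$ is convolution with $\Pi^2G$.

Let $T_R$ be the smooth dyadic piece of $T$ with $|t-t'|\sim R$. We claim
$$\|T_R\|\lesssim R,\qquad\|wT_Rw\|\lesssim\sigma/R .$$
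The first bound is trivial. The second is Schur's test with test function $w$. For $R\le1$ it follows from $\|\Pi^2G\|_\infty\lesssim\lambda$. For $R\ge1$, $\Pi^2$ acts as convolution along $(1,V)$ with a Schwartz function, and only the sectors meeting $\Gamma_+\cap\Gamma_-$ matter. Shifts by at most $R/10$ are covered by (4.2). Longer shifts give $O(R^{-10})$ times the area of those sectors, which is $O(\lambda^{1/2})$.

We sum over level sets as in [KT]. Let $1_h$ be the indicator of $\{w\sim h\}$. Summing in $R$ gives $\|1_hT1_h\|\lesssim\sigma^{1/2}/h$. Factoring $T$ through $L^2_x$ on intervals of length $R$ then gives $\|1_hT_R\|^2\lesssim R\sigma^{1/2}/h$. So for $h\ge h'$,
$$\sqrt{hh'}\,\|1_hT1_{h'}\|\lesssim\sqrt{hh'}\sum_R\min\Big(\frac{R^{1/2}\sigma^{1/4}}{h^{1/2}},\frac\sigma{Rhh'}\Big)\lesssim\sigma^{1/2}(h'/h)^{1/6}.$$
This proves (a).

*Proof of (b).* Terms with a high modulation factor are bounded by Hölder and Strichartz, with that factor in $L^{q_0}_tL^2_x$. For the remaining term, let $u,v,N$ consist, before the modulation cutoff, of $m_1,m_2,m_3$ free pieces of norm at most $1$. It suffices to gain a power of each $m_j$ over the bound $(m_1m_2m_3)^{1/2}$ from (a).

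Interpolating $uv$ between $L^{5/4}_tL^{5/3}_x$ and $L^\infty_tL^1_x$ in (4.3) gains a power of $m_1m_2$. To gain in $m_3$, normalize $u,v$ in $U^2$ and put $A(t)=\|uv(t)\|_{5/3}^{5/4}\in L^1_t$. On $\{w>LA(t)\}$ we have $\iint w^3\lesssim L^{-1/3}$. On the complement we have $\iint w|\Pi N|^2\lesssim L\|N\|_{L^\infty L^2}^2$. Take $L=m_3^{1/2}$. The geometric mean of the two gains finishes the proof. ∎

For $5/6\le s\le7/8$ we obtain
$$\begin{aligned}
\Big\|\int^te^{i(t-t')\Delta}(v\operatorname{Re}P_\lambda N)\Big\|_{Y^s}&\lesssim\max(\lambda^{-2/5},\lambda^{-1/10})\|N\|_{V^q}\|v\|_{X^s},\\
\Big\|\int^te^{-i(t-t')D}DP_\lambda(u\bar v)\Big\|_{U^{q'}}&\lesssim\min(\lambda^{3/5},\lambda^{-1/30})\|u\|_{X^{5/6}}\|v\|_{X^{5/6}}.
\end{aligned}\tag{4.4}$$
These follow from (4.1), except in the first line when $v$ has frequency of size $\mu$ with $1\le\mu\ll\lambda$. In that case one factor has modulation $\gtrsim\lambda^2$. Put it and one Schrödinger factor in $L^q_t$. Strichartz and Bernstein then bound the form by $\lambda^{-1+C(q-2)}\mu^{3/4}$, which suffices.

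### 4.3. Inverse estimate

A *packet* of scale $R\ge1$, direction $\omega$ and frequency $\xi$ is a translate of
$$\varphi(x)=R^{-1}\exp\big(i\xi\cdot x-|x\cdot\omega|^2/R^2-|x\wedge\omega|^2/R\big).$$
It is an *$\epsilon$-spot* of $f$ if $|(f|\varphi)|\ge\epsilon\langle\xi\rangle$. A spot of a pair is a spot of either component. Let $\|f\|_{Z(J)}$ be the supremum of those $\epsilon$ for which some $f(t)$, $t\in J$, has an $\epsilon$-spot of scale at most $|J|$.

The following facts hold on bounded sets, with constants depending on $\epsilon$.

**(Z1)** Multiply $f$ or $\hat f$ by a bounded function of bounded variation on every line. If the product has an $\epsilon$-spot, then $f$ has an $\epsilon'$-spot of the same scale and direction. Indeed, the modified packets form a precompact set after rescaling, and modulated translates of a Gaussian span $L^2$.

**(Z2)** If the free evolution of a packet has an $\epsilon$-spot at time $t$, of scale $R'$ and direction $\omega'$, then $R'\sim R$, $|\omega\wedge\omega'|\lesssim R^{-1/2}$ and $|t|\lesssim R$. The first two claims follow by comparing the moduli of the Fourier transforms. The last is van der Corput's lemma in a direction orthogonal to $\omega$ and $\xi$.

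**(Z3)** A function bounded in $V^q$ has $Z$ norm at least $\epsilon$ on boundedly many disjoint intervals. The directions of its $\epsilon$-spots of scale at least $R$ lie in boundedly many caps of radius $O(R^{-1/2})$. To see this, reduce to a free solution. An almost orthogonal family of its spots, pulled back to time $0$, has bounded size. Apply (Z2) to a maximal family.

**Lemma 4.2.** *Let $|J|\ge1$ and let $u,v,N$ lie in the unit ball of $V^q(J)$. Suppose all frequencies are at most $1/\epsilon$, those of $N$ are at least $\epsilon$, and $|\Lambda_J(N,v,u)|\ge\epsilon$. Then $u,v,N$ have $\epsilon'$-spots at times in $J$, of a common scale $R\le|J|$. Their frequencies are within $O(R^{-1/2})$ of*
$$\tfrac{1+r}2\omega,\qquad\tfrac{1-r}2\omega,\qquad r\omega \tag{4.5}$$
*respectively, for some $r\sim1$ and $|\omega|=1$. All constants depend only on $\epsilon$.*

*Proof.* By Lemma 4.1 with a slightly larger $q$, we may assume that the three functions are free on a subinterval. Call their frequencies $\xi$, $\eta$ and $k=\xi-\eta$. Let $\Phi=|\xi|^2-|\eta|^2-|k|$, and let $z$ be the component of $\xi$ orthogonal to $k$.

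Decompose smoothly into the regions $|z|+|\Phi|^{1/2}\sim\theta$, with $\theta$ dyadic. Then split $k$ into boxes of radial size $\theta^2$ and angular size $\theta$. Index the pieces by $\kappa$. In each piece the three frequencies lie in parallel boxes of size $\theta^2\times\theta\times\theta$ around a triple (4.5).

Rescale the boxes to unit size and time by $\theta^2$. The dispersion relations and the cutoff are then uniformly smooth. We subdivide boundedly many times and expand the cutoff in a Fourier series.

- If $|\Phi|\gtrsim\theta^2$, integrate in time.
- Otherwise $|z|\sim\theta$, and the three rescaled group velocities are uniformly non-collinear. The common tangent direction of the surfaces is $k\wedge z$, and all three Hessians are positive on it. Theorem B applies with some $p<1$.

In both cases $|\Lambda_\kappa|\lesssim\prod_ja_j^{1-c}\zeta_j^c$. Here $a_j$ and $\zeta_j$ are the $L^2_x$ and $L^\infty_{t,x}$ norms of the rescaled pieces.

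Splitting the Fourier transforms into level sets, we deduce that for some $p<2$
$$|\Lambda_\kappa|\lesssim\prod_jb_{j,\kappa},\qquad b_{j,\kappa}=\theta^{2-4/p}\|\hat f_j\|_{L^p(\text{box})},$$
where the $f_j$ are the data. For $u$ and $N$ the boxes with a given $\theta$ have bounded overlap. Splitting $\hat f_j$ at height $\theta^{-2}$, as in [BV], shows that $b_j\in\ell^s$ for every $s>2$.

For $v$ the boxes may overlap near the origin. If $b_\kappa\ge\beta$, then the set $\{\beta^C\le\theta^2|\hat f|\le\beta^{-C}\}$, of measure $O(\beta^{-2C}\theta^4)$, fills a fraction $\beta^{C'}$ of the box. This happens for $\beta^{-O(1)}$ values of $\theta$. A box shares a fraction $1/L$ of its volume with only $L^{O(1)}$ boxes of the same $\theta$. By Cauchy–Schwarz there are $\beta^{-O(1)}$ such $\kappa$. So $b\in\ell^s$ for some $s<\infty$.

Hence $\sum_\kappa|\Lambda_\kappa|^{1-c'}\lesssim1$, and some $|\Lambda_\kappa|\gtrsim1$. For this piece all $\zeta_j\gtrsim1$ and $\theta^2|J|\gtrsim1$. Expanding in Gaussians as in (Z1) gives the spots, with $R\sim\theta^{-2}$. ∎

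## 5. Convexity of the interaction front

Fix $\lambda_0>0$. In the nonlinearity of (1.1), keep the dyadic terms with wave frequency $\lambda\ge\lambda_0/4$ and Schrödinger frequencies at most $100\langle\lambda\rangle$. Let $\mathcal D_J(\mathbf f,\mathbf g)$ be the resulting bilinear Duhamel integral, started at $\min J$.

By (4.4), $\mathcal D_J$ maps $\mathcal X\times\mathcal X$ to $\mathcal Y$, and large $\lambda$ contribute little. By Lemma 4.2, on bounded subsets of $\mathcal X(J)$ with $|J|\ge1$,
$$\|\mathcal D_J(\mathbf f,\mathbf g)\|_{\mathcal Y}\to0\quad\text{uniformly as }\min(\|\mathbf f\|_{Z(J)},\|\mathbf g\|_{Z(J)})\to0. \tag{5.1}$$

**Proposition 5.1.** *Let $J_n$ be compact intervals and let $\mathbf v_n\in C(J_n;\mathcal H)\cap\mathcal Y(J_n)$ be bounded by $B$ in $\mathcal H$, with wave frequencies at least $\lambda_0$. Suppose the first components satisfy $\|P_{\le\mu}v_n\|_{L^\infty_{t,x}}\to0$ for each $\mu$, and*
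$$\|\mathbf v_n-U(t-\min J_n)\mathbf v_n(\min J_n)-\mathcal D_{J_n}(\mathbf v_n,\mathbf v_n)\|_{\mathcal Y}\to0.$$
*Then $\limsup\|\mathbf v_n\|_{\mathcal Y}\le C(B,\lambda_0)$.*

*Proof.* Otherwise a diagonal argument gives such a sequence with norms tending to infinity. We drop the index $n$.

Cut $J_n$ into consecutive intervals $I_i=[t_i,t_{i+1}]$ with $\|\mathcal D_{I_i}(\mathbf v,\mathbf v)\|_{\mathcal Y}=1$, and discard the remainder. Their number tends to infinity and $\|\mathbf v\|_{\mathcal Y(I_i)}\lesssim1$. The decay of $v$ in $L^\infty$ forces $\min|I_i|\to\infty$. By (5.1), $\|\mathbf v\|_{Z(I_i)}\ge2\epsilon_0$ for some $\epsilon_0>0$.

Truncate $\mathbf v$ at a frequency $\mu_n\to\infty$ that grows more slowly than any power of $\min|I_i|$. The equation still holds up to $o(1)$ on any bounded number of the $I_i$, and $\|\mathbf v\|_{Z(I_i)}\ge\epsilon_0$.

Choose the index $i$ and a unit vector $e$ uniformly at random. Probabilities are understood as limits in $n$ along a fixed ultrafilter.

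**Step 1. Free waves rarely refocus.** *For each $\epsilon$ there is $k$ such that, for every $K>k$, with probability at least $0.99$ the free evolution of $\mathbf v(t_i)$ has $Z$ norm at most $\epsilon$ on $[t_{i+k},t_{i+K}]$ and on $[t_{i-K},t_{i-k}]$.*

Otherwise there are arbitrarily many disjoint ranges $[k,K]$, each failing with probability at least $0.01$. This contradicts (Z3).

**Step 2. Thin slabs are negligible.** *For each $k$ and $\epsilon$ there is $\eta>0$ such that, with probability at least $0.99$, the interval $W=[t_{i-k},t_{i+k}]$ has two properties. Every $I_j\subset W$ has length at least $\eta|W|$. Also $\|g\mathbf v\|_{Z(W)}\le\epsilon$ whenever each $g(t)$ is a function of $e\cdot x$ of variation at most $2$, supported in a slab of width $\eta|W|$.*

We claim that, for each $\epsilon'$, the probability of an $\epsilon'$-spot of scale $R\le\eta|W|$ during $W$ tends to $0$ with $\eta$. This gives the first property, since $I_j$ carries a spot of scale at most $|I_j|$. By (Z3), with high probability all $\epsilon'$-spots then have $|e\cdot\omega|\ge\eta$. Packets of those shapes have little mass in much thinner slabs than $\eta^2|W|$, and (Z1) handles all other shapes. So the second property follows after decreasing $\eta$.

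Suppose the claim fails. After passing to a subsequence and possibly reversing time, a fixed proportion of the $i$ have an $\epsilon'$-spot at a time $t\in I_i$ with $R=o(t-t_{i-2k})$. For large fixed $K$, some block of $K$ consecutive intervals contains $\gtrsim K$ of these with disjoint $[t_{i-2k},t]$. Let $\mathbf f$ be the free evolution from the start of the block.

Fix one such spot and put $J_L=[t-LR,t]$. For $L'>L$ we have on $J_L$
$$\mathbf v=\mathbf f+\mathbf g_1+\mathbf g_2+\mathcal D_{J_L}(\mathbf v,\mathbf v)+o(1).$$
Here $\mathbf g_1$ and $\mathbf g_2$ are the free waves generated before $J_{L'}$ and during $J_{L'}\setminus J_L$. The Duhamel integral has bounded $q$-variation, so we can fix $L$ such that $\lim_n\|\mathbf g_2\|_2$ is small for all $L'$. By (Z2), a packet that is tested in $Z(J_L)$ evolves to a function with small $Z$ norm before $J_{L'}$, if $L'$ is large. Lemma 4.2 then makes $\|\mathbf g_1\|_{Z(J_L)}$ small.

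The free solution $\mathbf f+\mathbf g_1+\mathbf g_2$ is bounded independently of $K$. If $\|\mathbf f\|_{Z(J_L)}$ were small, then (5.1) and a continuity argument would give $\|\mathbf v\|_{Z(J_L)}<\epsilon'$. So $\|\mathbf f\|_Z$ is bounded below, independently of $K$, on $\gtrsim K$ disjoint intervals. This contradicts (Z3).

**Step 3. A two-point estimate in half-spaces.** Let $J$ be a union of $K$ consecutive $I_i$, and let $r$ be a fixed small multiple of $|J|$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $s\in\mathbb R$ and a bounded slope $\kappa$, put
$$\chi_j=\chi\big((e\cdot x-\kappa t-s)/r-2j\big),\qquad j\ge0 .$$
Let $\mathsf v$ be the $e$-component of the group velocity, and let $\beta=r^{-1/10}$.

For $\mathbf f$ with frequencies $O(\mu_n)$ and wave frequencies $\gtrsim\lambda_0$, and for large $n$,
$$\|\chi_j\mathbf f\|_{\mathcal X(J)}\lesssim\|\mathbf f\|_{\mathcal Y(J)}, \tag{5.2}$$
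with a constant independent of $K$ and $r/|J|$. It suffices to check this for free $\mathbf f$. Split it smoothly into pieces on which $\mathsf v=\mathsf v_l+O(\beta)$. On each piece, $U(-t)\chi_jU(t)$ is multiplication by $\chi_j(t,x+t\mathsf v_le)$ up to $O(\beta)$. This multiplier is monotone in $t$, so it contributes a bounded $2$-variation. The error has time derivative $O(\mu_n/r)$, so its $2$-variation is $o(1)$. The pieces, and the unit cubes, stay almost orthogonal up to $O(r^{-\infty})$.

Write $1=\Pi_-+\Pi_+$ with smooth monotone functions of $\mathsf v$, where $\pm(\mathsf v-\kappa)\ge-\beta$ on the support of $\Pi_\pm$. Fix $[t_-,t_+]\subset J$ and put $b_j=\|\mathcal D_{[t_-,t_+]}(\chi_j\mathbf v,\chi_j\mathbf v)\|_{\mathcal Y}$. Solve for $\Pi_-\mathbf v$ forward from $t_-$ and for $\Pi_+\mathbf v$ backward from $t_+$. By non-stationary phase, sources within distance $r/2$ of $\{\chi_j\ne1\}$ contribute $O(r^{-\infty})$ on the support of $\chi_{j+1}$. Hence, in $\mathcal X$,
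$$\chi_{j+1}\mathbf v=\chi_{j+1}\sum_\pm\Pi_\pm U(t-t_\pm)\mathbf v(t_\pm)+O(b_j)+o(1). \tag{5.3}$$

We now choose constants in order.

- Take $b$ small compared with the constants in (5.3) and the norm of $\mathcal D$.
- Take $\epsilon_1<\epsilon_0$ so that, for functions of the size allowed by (5.3) with $b_j\le1$, a $Z$ norm at most $\epsilon_1$ gives the bound $b/100$ in (5.1).
- Take $k$ from Step 1, with $\epsilon$ so small that, by (Z1), each free term in (5.3) has $Z$ norm at most $\epsilon_1/2$ on the ranges covered there.

Group the $I_i$ in $J$ into *windows* of $k$ intervals. A window is *regular* if Step 1 applies at both of its endpoints. Define the front of a window $W$ by
$$\sigma_W(\kappa)=\sup\{s'-\kappa t:\ t\in W,\ 1_{\{e\cdot x>s'\}}\mathbf v(t)\text{ has an $\epsilon_1$-spot of scale}\le|W|\}.$$
It is finite. By Step 2 applied to $J$, (5.1) and (5.2), we may assume that $r/|J|$ is so small that $|b_j-b_{j+1}|\le b/4$ always holds.

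*Claim. There is $\kappa_0$, independent of $K$, with the following property. Let $W$ precede $W'$, both regular, let $|\kappa|\le\kappa_0$, and let $s\ge\max(\sigma_W(\kappa),\sigma_{W'}(\kappa))$. Then $\|\chi_1\mathbf v\|_{\mathcal X}\lesssim1$ on the convex hull $[t_-,t_+]$ of $W\cup W'$. The condition on $W'$ can be dropped if $\kappa=\kappa_0$, and that on $W$ if $\kappa=-\kappa_0$.*

Suppose $b_j\le b$. On $W$ and $W'$, the function $\chi_{j+1}\mathbf v$ has $Z$ norm at most $\epsilon_1$, because $\chi_{j+1}$ is an average of indicators of half-spaces beyond the front. Between the two windows, the free part of (5.3) has $Z$ norm at most $\epsilon_1$. Hence $b_{j+1}\le b/4+Cb^2\le b/2$.

Consequently $b_{j+1}\le3b/4$ implies $b_j\le b$, then $b_{j+1}\le b/2$, then $b_j\le3b/4$. Since $b_j\to0$ as $j\to\infty$, we get $b_0\le b$, and (5.3) gives the bound.

If $\kappa=\kappa_0$ is large, $\Pi_+$ retains only Schrödinger frequencies $\gtrsim\kappa_0$. These are small in $H^{5/6}$, so nothing is needed on $W'$. The case $\kappa=-\kappa_0$ is symmetric.

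**Step 4. Strict convexity.** By (Z3) and (Z1) there is $k_1\ge1$ with the following property. In the setting of the claim, all the functions $1_{\{e\cdot x>s'\}}\chi_1\mathbf v$ have $Z$ norm at most $\epsilon_1/3$ on all but $k_1$ windows.

Let $\widetilde W$ be $W$ together with $100k_1$ windows on each side. Step 2 for $\widetilde W$ with threshold $\epsilon_1/3$ gives a constant $\eta_1$. Call $W$ *good* if it is regular and $\widetilde W$ has the properties in Step 2.

Only now choose $K$, very large. With positive probability, $J$ satisfies the assumption of Step 3 and at least half of its windows are good. We may also take $3r\le\eta_1|W|/2$ for every window. The part of a half-space that $\chi_1$ misses is then a thin slab. So, in the setting of the claim, all but $k_1$ of the good windows $W''$ between $W$ and $W'$ satisfy
$$\sigma_{W''}(\kappa)\le s-\tfrac12\eta_1|\widetilde W''|. \tag{5.4}$$

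Number the good windows $1,\dots,m$ in time order, and let $j(\kappa)$ be the largest index minimizing $\sigma_j(\kappa)$. For $j<j'$, the difference $\sigma_j-\sigma_{j'}$ is nondecreasing. It is also Lipschitz, with constant equal to the length $T$ of the hull of the two windows. So $j(\kappa)$ is nondecreasing.

Apply (5.4) with $s=\min_j\sigma_j(\kappa)$. It shows that two minimizers differ by at most $k_1+1$, so $j(\kappa)$ has jumps of at most that size. It also shows that $j(-\kappa_0)\le k_1+2$ and $j(\kappa_0)\ge m-k_1-1$.

Hence there are $\gtrsim m/k_1$ non-overlapping intervals $[\kappa,\kappa']$ such that $j(\kappa')\ge j(\kappa)+k_1+2$ and the two windows are at most $100k_1$ windows apart. For each, apply (5.4) with $s=\min_j\sigma_j(\kappa)+(\kappa'-\kappa)T$. Since $|\widetilde W''|\ge T$, this forces $\kappa'-\kappa\ge\eta_1/2$. So $m\lesssim k_1\kappa_0/\eta_1$, which is false for large $K$. ∎

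## 6. Scattering

**Proposition 6.1.** *For every $B$ there is $\delta>0$ with the following property. Let $\mathbf u$ be a solution on $[0,\infty)$ with $\|\mathbf u(t)\|_{\mathcal H}\le B$ and $\|u(t)\|_4\le\delta$. If $N(0)\in\dot H^{-1/2}$, or if $e^{itD}N(t)\rightharpoonup0$ as $t\to\infty$, then $\mathbf u$ scatters.*

*Proof.* Let $z_\lambda(N,I)$ be the norm of the first operator in (4.4), acting on $v$, from $X^{7/8}(I)$ to $Y^{7/8}(I)$. Put $z=\sum_\lambda z_\lambda$. For $\lambda\le1$ we have trivially $z_\lambda\lesssim\lambda^{3/2}|I|$. By the local theory [GTV], $N$ is locally in $V^2$. So $z(N,I)$ is finite and continuous in the endpoints of $I$.

Cut $[0,\infty)$ into consecutive intervals with $z=1/2$, called *events*. On an event $\|u\|_{Y^{7/8}}\lesssim1$, and (4.4) bounds the Duhamel part of $N$. We show that there are finitely many events.

For any $K$ disjoint intervals we have $\sum\Theta(I,I')\lesssim K^{1.02}$. Indeed, given $I$, there are $n_l\lesssim\min(2^l,K)$ longer intervals at distance about $2^l|I|$, and they contribute $O(2^{-0.49l}n_l^{0.51})$. By (4.1), a free wave $N$ therefore satisfies
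$$\sum_Iz_\lambda(N,I)\lesssim\langle\lambda\rangle^C\gamma_\lambda K^{0.51}\|P_\lambda N(0)\|_2. \tag{6.1}$$
Approximating by free pieces, we obtain the following.

**(D)** If $N$ is bounded in $U^{q'}$ and has frequencies at least $\lambda_0$, then the mean of $z(N,I)$ over $K$ disjoint intervals tends to $0$ uniformly as $K\to\infty$.

**Step 1. Low frequencies.** *If there are infinitely many events, there are arbitrarily large $K$ such that the mean of $z_\lambda$ over the first $K$ events is $O(\lambda^{1/10})$ for all $\lambda\le1$. The constant depends only on $B$.*

On a block of $K$ events starting at $t_0$, write $N$ as a free wave plus the contributions of the events. By (4.1), (4.4) and (6.1), the mean of $z_\lambda$ is
$$\lesssim\lambda^{1/5}K^{0.02}+\lambda^{-2/5}K^{-0.49}\|P_\lambda N(t_0)\|_2. \tag{6.2}$$
If $\lambda\ge K^{-1/2}$, apply this on sub-blocks of about $\lambda^{-2}$ events. If $\lambda<K^{-1/2}$ and $N(0)\in\dot H^{-1/2}$, apply it with $t_0=0$.

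It remains to treat $\lambda<K^{-1/2}$ when $e^{itD}N(t)\rightharpoonup0$. Let $K(\tau)$ be the number of events contained in $[0,\tau]$. If $K(\tau)\ge\tau^{2/3}$ for arbitrarily large $\tau$, the trivial bound gives a mean $\lesssim\lambda^{3/2}\tau/K(\tau)\le\lambda^{1/2}$.

Otherwise there are arbitrarily large $\tau$ with $K(R)\le2K(\tau)(R/\tau)^{3/4}$ for all $R\ge\tau$. Take $K=K(\tau)$, and write $N$ as its weakly convergent Duhamel integral from $+\infty$. The events that start before $2\tau$ give the first term of (6.2). For those that start in $[R,2R)$ with $R\ge2\tau$, Hölder's inequality gives
$$\sum\Theta\lesssim(\tau/R)^{0.49}\big(K\,K(2R)\big)^{0.51}\lesssim K^{1.02}(\tau/R)^{0.1}.$$
This is summable over dyadic $R$.

**Step 2. Finitely many events.** Suppose that for each $n$ there is a solution $\mathbf u_n$ with $\delta=1/n$ and infinitely many events. By Step 1, each has blocks of any prescribed length on which $\sum_{\lambda\le1}\lambda^{-1/20}z_\lambda$ has bounded mean.

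Define $h=\operatorname{dist}(2|\xi|,2\mathbb Z+1)$ for Schrödinger frequencies and $h=\operatorname{dist}(|k|,2\mathbb Z)$ for wave frequencies. This function takes the same value at the three points (4.5).

Fix a large $m$ and blocks of length $K_m$. On them $\mathbf u_n$ is bounded in $Y^{7/8}\times U^{q'}$. Approximate by free pieces and pass to a subsequence. Then all but countably many $h_0\in[1/m,2/m]$ satisfy
$$\lim_{\beta\to0}\limsup_n\|1_{|h-h_0|\le\beta}\,\mathbf u_n\|_{L^\infty L^2}=0 .$$
Fix such an $h_0$. Write $\mathbf u_n=\mathbf u_n'+\mathbf u_n''+(0,N_n^\flat)$, where $\mathbf u_n'$ is the part with $h>h_0$ and $N_n^\flat$ is the part of the wave with $|k|\le h_0$.

In the nonlinearity, very low wave frequencies are uniformly negligible by the choice of blocks and (4.4). Very high frequencies are uniformly negligible in $\mathcal Y$ by (4.4) and the $Y^{7/8}$ bound. In the remaining range, the scale in Lemma 4.2 must tend to infinity, because $\|u_n\|_4\to0$. So two kinds of interaction tend to zero: those that mix $h>h_0$ with $h\le h_0$, and those with a Schrödinger frequency above $100\langle\lambda\rangle$.

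Thus Proposition 5.1 applies to $\mathbf u_n'$ with $\lambda_0=1/m$. Its bound does not depend on $K_m$. By (D), we can choose $K_m\geq m$ so that the mean of $z(N_n',I)$ is at most $1/m$ for large $n$. The mean of $z(N_n^\flat,I)$ is then $O(m^{-1/20})$.

Now fix $K$ and let $m\to\infty$, with $n=n(m)$ large. Choose sub-blocks of $K$ events on which $z(N')$ and $z(N^\flat)$ tend to zero. On them, $\mathbf u''$ satisfies the hypotheses of Proposition 5.1 with $\lambda_0=1$. By (D), the mean of $z(N'')$ is below $1/4$ if $K$ was chosen large. This contradicts $z(N,I)=1/2$.

**Step 3. Convergence in $\mathcal H$.** We now have $\mathbf u\in Y^{7/8}\times U^{q'}$ on $[0,\infty)$. So $N$ scatters in $L^2$.

Consider the terms $P_\lambda N\cdot u$ in which $u$ has frequency of size $\mu$, with $1\le\mu\ll\lambda$. Test them against $Y^{-1}$ and localize to cubes of side $\mu$. The factor with modulation $\gtrsim\lambda^2$ can now be put in $L^{q'}_t$, which gives the bound $\lambda^{-2/q'}\mu^{3/4}$. As $2/q'>1$, the Duhamel integral of these terms lies in $X^1$.

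The other terms define a linear operator on $X^1([T,\infty))$. Its norm is small for large $T$, by (4.1) for large $\lambda$, and by (D) and dominated convergence for the other $\lambda$. A Neumann series gives $u\in X^1$, so $u$ scatters in $H^1$. ∎

The next lemma says that a bounded solution cannot focus radiation from the distant past.

**Lemma 6.2.** *Let $\hat{\mathbf g}\in C_c^\infty(\mathbb R^3\setminus0)^2$, and let $\mathbf u$ be a solution bounded by $B$ on $[\tau,\tau']$, $\tau\ge1$. Then $(\mathbf u(t)|U(t)\mathbf g)$ varies by at most $C(B,\mathbf g)\tau^{-c}$ on this interval. The same holds for negative times.*

*Proof.* We may assume $\tau'\le2\tau$. For $u$, use $nu\in L^1$ and the dispersive estimate.

For $N$, split the test function into pieces $g_\nu$ in sectors of angle $\tau^{-1/2}$. With $\chi_\nu=\langle\tau^{-1/2}(x-t\nu)\rangle^{-4}$, we have
$$\|g_\nu\|_2^2\lesssim\tau^{-1},\qquad\sum_\nu\chi_\nu\lesssim1,\qquad|De^{-itD}g_\nu|\lesssim\tau^{-1}\langle x\cdot\nu-t\rangle^{-2}\chi_\nu^2 .$$
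Local mass conservation gives $\sum_\nu\sup_t\int\chi_\nu\rho\lesssim\tau^{1/2}$. So the supremum exceeds $\tau^{-1/4}$ for only $O(\tau^{3/4})$ sectors. The sum of these $g_\nu$ has norm $O(\tau^{-1/8})$, and is harmless because $N$ is bounded in $L^2$.

For the other sectors, $\|\chi_\nu^{1/2}u\|_4\lesssim\tau^{-1/32}$. Put $e_\nu(t)=\int\chi_\nu(n^2+|u|^2+|\nabla u|^2)$. Then
$$\|(i\partial_t+\Delta)(\chi_\nu u)\|_{H^{-1}}^2\lesssim\tau^{-1/16}e_\nu .$$
On an interval $I$ of length $\ell=\tau^{1/100}$, compare $P_{\le\ell}(\chi_\nu u)$ with a free solution. The one-dimensional $L^4_tL^\infty_x$ estimate in the direction $\nu$ gives
$$\int_I\!\int\langle x\cdot\nu-t\rangle^{-2}|\chi_\nu u|^2\lesssim(\ell^{-1/2}+\ell^4\tau^{-1/16})\int_Ie_\nu .$$
Summing in $I$ and $\nu$ bounds $\sum_\nu\iint\rho\,|De^{-itD}g_\nu|$ by $\tau^{-c}$, as required. ∎

## 7. Decomposition and classification

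Let $\mathcal N_B$ be the set of non-radiating solutions bounded by $B$. By [MN], weak limits of solutions are solutions. By Lemma 6.2, a solution bounded by $B$ is non-radiating exactly when
$$|(\mathbf w(t)|U(t)\mathbf g)|\le C(B,\mathbf g)|t|^{-c}\qquad(|t|\ge1)$$
for all test functions $\mathbf g$ as there. So $\mathcal N_B$ is closed under space-time translations and weak limits.

If $\mathbf u$ is bounded by $B$ for large $t$, then $\mathcal N_B$ contains all weak limits of $\mathbf u(t_n+t,x_n+x)$ with $t_n\to\infty$. Indeed, Lemma 6.2 shows that $U(-t)\mathbf u(t)$ has a weak limit. The free evolutions of this limit and of the initial data both vanish, and Lemma 6.2 then gives the bound above.

Let $\delta$ be as in Proposition 6.1. An element of $\mathcal N_B$ with $\|w\|_4\le\delta$ on a half-line scatters to zero, so it is zero. It follows that there is $L(B)$ such that
$$\sup_{t\in I}\|w(t)\|_4>\delta\qquad\text{if }0\ne\mathbf w\in\mathcal N_B\text{ and }|I|\ge L(B). \tag{7.1}$$
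Otherwise there are longer and longer maximal intervals on which $\|w_n\|_4\le\delta$. At their right ends $\|w_n\|_4=\delta$. Suitable translates then have a nonzero weak limit that is small on $(-\infty,0]$, which is impossible. In particular, nonzero elements of $\mathcal N_B$ have mass bounded below.

Let $\mathbf u_n$ be either $\mathbf u(t_n+\cdot)$ or a sequence in $\mathcal N_B$. Extract nonzero weak limits of its spatial translates one after another. By the mass bound the process stops. It yields a decomposition as in (1.2), with profiles in $\mathcal N_B$ and a vanishing remainder $\mathbf r_n=(r_n,R_n)$. By orthogonality,
$$\begin{aligned}
M(\mathbf u_n)&=\sum M(\mathbf w^j)+\|r_n(t)\|_2^2+o(1),\\
E(\mathbf u_n)&=\sum E(\mathbf w^j)+\|\nabla r_n(t)\|_2^2+\tfrac12\|R_n(t)\|_2^2+o(1).
\end{aligned}\tag{7.2}$$

*Proof of Theorem 1.1.* Suppose $\|u(t)\|_4\le\delta$ for all large $t$. Then every profile is zero by (7.1). Since $\|D^{1/2}\rho\|_2\lesssim\|u\|_{H^1}^2$, the condition $N\in\dot H^{-1/2}$ persists for finite times. Under that condition Proposition 6.1 gives scattering. This is case 1.

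Otherwise, the proof of (7.1) shows that the intervals on which $\|u\|_4\le\delta$ have bounded length. So $m\ge1$ for every sequence.

Consider all tuples $(\mathbf w^j)$ that arise from sequences $t_n\to\infty$, and let $m$ be their largest length. Take tuples $(\mathbf w_n^j)$ of this length, and times $\tau_n$. By a diagonal argument, the profiles of the $m$ sequences $\mathbf w^j_n(\tau_n+\cdot)$ together form another admissible tuple. Each sequence has at least one profile by (7.1), and hence exactly one by maximality.

By (7.2), the quantity $\sum_jS_1(\mathbf w^j)$ does not increase under this operation, and it strictly decreases unless all remainders tend to zero in $\mathcal H$. So its minimum over tuples of length $m$ is attained, and every member of a minimizing tuple is precompact. Proposition 3.3 and (7.2) now give
$$mM_0\le\sum_j\sqrt{E(\mathbf w^j)M(\mathbf w^j)}\le\sqrt{E(\mathbf u)M(\mathbf u)} .\qquad∎$$

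*Proof of Theorem 1.2.* By Theorem 1.1 and (7.1), every nonzero non-radiating solution has $EM\ge M_0^2$, and hence $S_a\ge2aM_0$.

Suppose $\mathbf u$ neither grows up nor disperses. Then it is global and bounded. By (7.2), each of its decompositions has exactly one profile, with $S_a\le2aM_0+\varepsilon^2$, and a remainder of size $O(\varepsilon)+o(1)$. Taking a precompact profile and applying Proposition 3.3 gives case 3.

Next, let $\mathbf w$ be a nonzero non-radiating solution with $S_a=2aM_0$. Every sequence of its time translates has one profile and a remainder tending to zero in $\mathcal H$. So $\mathbf w$ is precompact, and it lies in $\mathcal Q_a$ by Proposition 3.3.

If the trapping statement failed for some $\delta$, we would obtain nonzero $\mathbf w_n\in\mathcal N_{1/\delta}$ with $S_a(\mathbf w_n)\to2aM_0$ and $d_a(\mathbf w_n(0))\ge\delta/2$. By (7.1) and (7.2), a subsequence of their translates converges strongly to a solution $\mathbf w$ as in the previous paragraph. This is a contradiction. ∎

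*Proof of Theorem 1.3.* If $M=0$ the solution is free. Otherwise $S_a\le2aM_0$ for $a=M_0/M$. Apply Theorem 1.2 with $\varepsilon=0$ and let $\delta\to0$. ∎

## References

[BV] P. Bégout, A. Vargas, Trans. Amer. Math. Soc. 359 (2007).

[Be] I. Bejenaru, *The almost optimal multilinear restriction estimate for hypersurfaces with curvature: the case of $n-1$ hypersurfaces in $\mathbb R^n$*, arXiv:2002.12488.

[BC] J. Bourgain, J. Colliander, Int. Math. Res. Not. (1996).

[CHN] T. Candy, S. Herr, K. Nakanishi, Adv. Math. 384 (2021).

[CN] T. Candy, K. Nakanishi, *Scattering for the 4D Zakharov system below the ground state*, arXiv:2606.19634.

[DKM] T. Duyckaerts, C. Kenig, F. Merle, Commun. Pure Appl. Anal. 14 (2015).

[DR] T. Duyckaerts, S. Roudenko, Rev. Mat. Iberoam. 26 (2010).

[EKPV] L. Escauriaza, C. Kenig, G. Ponce, L. Vega, J. Eur. Math. Soc. 10 (2008).

[GTV] J. Ginibre, Y. Tsutsumi, G. Velo, J. Funct. Anal. 151 (1997).

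[GLNW] Z. Guo, S. Lee, K. Nakanishi, C. Wang, Comm. Math. Phys. 331 (2014).

[GN1] Z. Guo, K. Nakanishi, Int. Math. Res. Not. (2014).

[GN2] Z. Guo, K. Nakanishi, *Global dynamics above the ground state energy for the 3D Zakharov system*, arXiv:2608.14993.

[GNW] Z. Guo, K. Nakanishi, S. Wang, Adv. Math. 238 (2013).

[HHK] M. Hadac, S. Herr, H. Koch, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

[HPS] Z. Hani, F. Pusateri, J. Shatah, Comm. Math. Phys. 322 (2013).

[KT] M. Keel, T. Tao, Amer. J. Math. 120 (1998).

[Lie] E. Lieb, Ann. of Math. 118 (1983).

[Liu] J. Liu, *Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions*, arXiv:2611.38976.

[MN] N. Masmoudi, K. Nakanishi, Funkcial. Ekvac. 52 (2009).

[SSS] A. Seeger, C. Sogge, E. Stein, Ann. of Math. 134 (1991).

[T1] T. Tao, Dyn. Partial Differ. Equ. 1 (2004).

[T2] T. Tao, Dyn. Partial Differ. Equ. 4 (2007).

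[Ya] J. U. Yang, *An endline bilinear restriction estimate for paraboloids*, arXiv:2202.13905.

[Yi] Y. Yin, *Smooth asymptotically self-similar blow up for the scalar Zakharov system in dimension 3*, arXiv:2611.12052.

[Z] V. E. Zakharov, Sov. Phys. JETP 35 (1972).
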